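\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[numbers]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\COP}{\mathcal{COP}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\tQ}{\widetilde{\mathcal{Q}}}
\newcommand{\tK}{\widetilde{\mathcal{K}}}
\newcommand{\tnu}{\tilde{\nu}}
\newcommand{\tth}{\tilde{\vartheta}}
\DeclareMathOperator{\Diag}{Diag}

\title[Sum-of-squares certificates for all copositive matrices]{Polynomial degree sum-of-squares certificates for all copositive matrices}
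\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Vargas, Vera and Dickinson introduced inner approximations $\tQ_n^{(r)}$ of the copositive cone $\COP_n$, based on sum-of-squares certificates whose multiplier is any form of degree $r$ with nonnegative coefficients. They proved that the matrix encoding the stability number $\alpha(G)$ of a graph has such a certificate, with an exponential bound on $r$. Baek and Vargas later lowered the bound to $\alpha(G)-1$.

We extend finite convergence from graph matrices to the entire copositive cone, with a degree bound that is polynomial in the dimension: $\tQ_n^{(r)}=\COP_n$ for some $r=O(n^8\log n)$. We also show that the degree has to grow at least linearly in $n$, and that the bound $\alpha(G)-1$ is optimal for this hierarchy for every value of the stability number. These results answer two questions of Vargas, Vera and Dickinson.
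\end{abstract}

\maketitle

\section{Introduction}

The \emph{stability number} $\alpha(G)$ of a graph $G$ is the largest number of pairwise nonadjacent vertices. Like many other NP-hard parameters, it is the value of a linear program over the cone of copositive matrices. Membership in this cone is co-NP-complete to decide~\cite{MK87}, so one replaces the cone by a hierarchy of subcones described by sums of squares (sos). The basic question about such a hierarchy is which matrices it reaches, and at what level.

This paper studies that question for the hierarchy of \citet{VVD}. Its finite convergence was known for matrices of order at most five and for some combinatorially defined families, graph matrices among them. We prove it for every copositive matrix, at a level that is bounded by a polynomial in the order of the matrix. We complement this with lower bounds, which determine the worst case for the stability number exactly.

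\subsection{The copositive formulation of the stability number}
Let $\CS^n$ be the space of real symmetric $n\times n$ matrices, and let
\[
\COP_n=\{M\in\CS^n: x^TMx\ge 0 \text{ for all } x\in\R^n_+\}.
\]
For a graph $G$ on $n$ vertices with adjacency matrix $A_G$, \citet{dKP} showed that
\begin{equation}\label{eq:alpha}
\alpha(G)=\min\{t: t(A_G+I)-J\in\COP_n\},
\end{equation}
where $J$ is the all-ones matrix. We call $M_G=\alpha(G)(A_G+I)-J$ the \emph{graph matrix} of $G$.

\subsection{Certificates with a fixed multiplier}
Let $\CN_{n,r}$ be the cone of forms of degree $r$ in $x_1,\dots,x_n$ with nonnegative coefficients. Let $\CH^+_{n,r}$ be the cone of finite sums of terms $x^\beta g^2$, where $g$ is a form and $|\beta|+2\deg g=r+2$. Let $\CH_{n,r}$ be the subcone in which only forms $g$ of degree $0$ or $1$ are allowed. Set
\begin{align*}
\CK_n^{(r)}&=\{M\in\CS^n: (x_1+\dots+x_n)^r\,x^TMx\in\CH^+_{n,r}\},\\
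\CQ_n^{(r)}&=\{M\in\CS^n: (x_1+\dots+x_n)^r\,x^TMx\in\CH_{n,r}\}.
\end{align*}
The cones $\CK_n^{(r)}$ go back to \citet{Parrilo} and \citet{dKP}. The above description of them, and the cones $\CQ_n^{(r)}$, are due to \citet{PVZ}.

For $n\le4$, both hierarchies equal $\COP_n$ at level $0$~\cite{Diananda}. For $n=5$, the cones $\CK_5^{(r)}$ cover $\COP_5$~\cite{SV}, although none of them equals it~\cite{DDGH}. For $n\ge 6$, some copositive matrices lie in none of the cones $\CK_n^{(r)}$~\cite{LV}. In fact, for $n\ge5$ the cone $\COP_n$ is not a spectrahedral shadow~\cite{BKT}. Thus no certificate of this kind with a multiplier fixed in advance can work for all of $\COP_n$.

\subsection{Certificates with a free multiplier}
\citet{VVD} let the multiplier depend on the matrix, and defined
\[
\tQ_n^{(r)}=\{M\in\CS^n: p\cdot x^TMx\in\CH_{n,r}\text{ for some nonzero }p\in\CN_{n,r}\}.
\]
For a given $M$, membership is a semidefinite feasibility problem once $p$ is normalized. For our lower bounds we also use the larger cones $\tK_n^{(r)}$, defined in the same way with $\CH^+_{n,r}$ in place of $\CH_{n,r}$.

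Replacing $\COP_n$ in~\eqref{eq:alpha} by $\CK_n^{(r)}$, $\CQ_n^{(r)}$, $\tQ_n^{(r)}$ or $\tK_n^{(r)}$, and taking the infimum, gives bounds denoted by $\vartheta^{(r)}(G)$, $\nu^{(r)}(G)$, $\tnu^{(r)}(G)$ and $\tth^{(r)}(G)$, respectively. They satisfy
\begin{equation}\label{eq:chain}
\alpha(G)\le\tth^{(r)}(G)\le\tnu^{(r)}(G)\le\nu^{(r)}(G),\qquad \tth^{(r)}(G)\le\vartheta^{(r)}(G)\le\nu^{(r)}(G).
\end{equation}
The $\tnu$-rank of $G$ is the least $r$ with $\tnu^{(r)}(G)=\alpha(G)$, and the other three ranks are defined likewise.

The main convergence result of~\cite{VVD} states that $\tnu\text{-rank}(G)\le(n/\alpha(G)+1)^{\alpha(G)}$. The same paper shows that $\tQ_5^{(1)}=\COP_5$. De Klerk and Pasechnik~\cite{dKP} had conjectured that the $\vartheta$-rank is at most $\alpha(G)-1$. After partial results in~\cite{PVZ,GL,SV}, the conjecture was recently proved in the following stronger form.

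\begin{theorem}[\citet{BV}]\label{thm:BV}
For every graph $G$ on $n\ge1$ vertices, $M_G\in\CQ_n^{(\alpha(G)-1)}$.
\end{theorem}

Baek and Vargas also showed that each copositive matrix with unit diagonal and entries in $\{-1,0,1\}$ belongs to some cone $\tQ_n^{(r)}$. Both of their proofs rest on identities specific to the combinatorial structure of the matrix. Two questions from~\cite[Section 8]{VVD} are not addressed by these results.
\begin{itemize}
\item[(Q1)] For each $n$, is there a level $r$ at which $\tQ_n^{(r)}=\COP_n$?
\item[(Q2)] Is the $\tnu$-rank unbounded?
\end{itemize}
Regarding (Q1), to our knowledge it was open even whether the union of all the cones $\tQ_n^{(r)}$ is $\COP_n$. Regarding (Q2), the largest $\tnu$-rank found in~\cite{VVD} is $2$. The graphs used there to show that the $\nu$-rank can be as large as $\alpha(G)-1$ all have $\tnu$-rank $1$.

\subsection{Contribution}
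We answer both questions affirmatively. Our main result (Theorem~\ref{thm:main}) is that, for $n\ge5$,
\[
\tQ_n^{(r)}=\COP_n\qquad\text{whenever } r\ge 2000\,n^8\lceil\log_2n\rceil .
\]
The level does not depend on the entries of the matrix or on its zeros. Hence the hierarchy solves every copositive program exactly at a polynomial level. We also obtain a polynomial degree bound in Hilbert's 17th problem for even quartic forms (Corollary~\ref{cor:hilbert}).

The proof has two parts. In Section~\ref{sec:local} we build $n$ explicit forms from the Schur complements of a copositive matrix that is not positive semidefinite. We show that at each point of the open orthant, one of these forms is positive by a margin that depends only on $n$. In Section~\ref{sec:global} we turn such a pointwise statement into an inequality between coefficients, with control on the degree.

For graph matrices, the level given by Theorem~\ref{thm:BV} is smaller than our general one. In Section~\ref{sec:lower} we show that it cannot be lowered, even with a free multiplier and squares of any degree. For every $a\ge2$, all four ranks of the line graph of $K_{2a+1}$ equal $a-1$, while its stability number is $a$ (Theorem~\ref{thm:matching}). In particular, the bound conjectured by de Klerk and Pasechnik is sharp for their own hierarchy. We also show that the level in (Q1) must be at least linear in $n$ (Theorem~\ref{thm:linear}). These lower bounds use known pseudo-expectations; what we add is an argument that makes them effective against every multiplier.

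\section{Preliminaries}

We let $\N$ include $0$ and write $\N^n_d=\{\beta\in\N^n:|\beta|=d\}$, so that $|\N^n_d|\le(d+1)^{n-1}$. The all-ones vector is $e$, the unit vectors are $e_1,\dots,e_n$, and $\R^n_{++}$ is the open positive orthant. For $F\subseteq[n]$ we write $x^F=\prod_{i\in F}x_i$, and $M_F$ is the principal submatrix of $M$ indexed by $F$. The empty matrix counts as positive definite and has determinant $1$.

For a polynomial $f=\sum_\beta f_\beta x^\beta$ we put
\[
|f|=\sum_\beta|f_\beta|\,x^\beta,\qquad \|f\|_1=|f|(e).
\]
As in~\cite{VVD}, $f\ge_c g$ means that $f-g$ has nonnegative coefficients. We use throughout that
\[
\CN_{n,r+2}\subseteq\CH_{n,r},\qquad \CN_{n,d}\cdot\CH_{n,r}\subseteq\CH_{n,r+d},\qquad \CN_{n,d}\cdot\CH^+_{n,r}\subseteq\CH^+_{n,r+d}.
\]
In particular, all four hierarchies increase with $r$. They consist of copositive matrices, since a nonzero $p\in\CN_{n,r}$ is positive on $\R^n_{++}$.

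\section{Local certificates from Schur complements}\label{sec:local}

In this section we attach forms $R_0,\dots,R_{n-1}$ to a matrix $M$. Each $R_k$ is what remains of a multiple of $x^TMx$ after completing squares. We then show that, for copositive $M$, these remainders cannot all be negative or nearly cancel at the same point.

\subsection{Bordered minors}
Let $M\in\CS^n$ and $F\subseteq[n]$. Let $B_F(x)$ be the matrix whose columns are the vectors $e_i$ for $i\in F$, followed by $x$. Define
\[
\Delta^M_F(x)=\det\big(B_F(x)^TMB_F(x)\big)=\det\begin{pmatrix}M_F&(Mx)_F\\ (Mx)_F^T&x^TMx\end{pmatrix}.
\]
This is a quadratic form in $x$. When $M_F$ is invertible, it equals $\det M_F$ times the quadratic form of the Schur complement of $M_F$ in $M$.

For $0\le k\le n-1$, let $\CF_k$ be the family of sets $F$ of size $k$ with $M_F\succ0$, and put
\[
E^M_k=\sum_{F\in\CF_k}\det(M_F)\,(x^F)^2,\qquad R^M_k=\sum_{F\in\CF_k}(x^F)^2\,\Delta^M_F(x).
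\]
We omit the superscript $M$ when the matrix is clear. Note that $E_k\in\CN_{n,2k}$, that $R_k$ is a form of degree $2k+2$, and that $R_k\ne0$ implies $E_k\neq0$.

\begin{lemma}\label{lem:squares}
For every $M\in\CS^n$ and every $k$, we have $E_k\cdot x^TMx-R_k\in\CH_{n,2k}$.
\end{lemma}
\begin{proof}
For $F\in\CF_k$, the Schur determinant formula gives
\[
\det(M_F)\,x^TMx-\Delta_F(x)=\det(M_F)\,(Mx)_F^TM_F^{-1}(Mx)_F .
\]
The right-hand side is a sum of squares of linear forms. Multiply by $(x^F)^2$ and sum over $F$.
\end{proof}

The sum of $\Delta_F$ over \emph{all} sets $F$ has a closed form. For positive definite $M$, this is the formula for the expected Schur complement under determinantal sampling; see \citet{MDK}. For a matrix $M$ with $I+M\succ0$, we write
\[
\psi(M)=M(I+M)^{-1}=I-(I+M)^{-1}.
\]

\begin{lemma}\label{lem:sum}
If $I+M\succ0$, then $\sum_{F\subseteq[n]}\Delta^M_F(x)=\det(I+M)\;x^T\psi(M)x$.
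\end{lemma}
\begin{proof}
We compute the determinant of
\[
\begin{pmatrix}M&Mx\\ x^TM&x^TMx\end{pmatrix}+\begin{pmatrix}I&0\\0&0\end{pmatrix}
\]
in two ways. By multilinearity, it is the sum of those principal minors of the first matrix that contain the last index. This is the left-hand side. By the Schur determinant formula, it is $\det(I+M)\,x^T\big(M-M(I+M)^{-1}M\big)x$. This is the right-hand side.
\end{proof}

Only sets with $M_F\succ0$ appear in the forms $R_k$. The next lemma shows that the other sets contribute at most a second-order amount in the smallest eigenvalue of $M$.

\begin{lemma}\label{lem:compare}
Let $\lambda>0$ and $t\ge2\lambda$, and assume $M\succeq-\lambda I$. Put $M'=M+tI$. For all $F\subseteq[n]$ and $x\in\R^n$, the following hold.
\begin{itemize}
\item[i)] $|\Delta^M_F(x)|\le\Delta_F^{M'}(x)$.
\item[ii)] If $M_F$ is not positive definite, then $\Delta^M_F(x)\le\big(\frac{\lambda}{t-\lambda}\big)^2\Delta_F^{M'}(x)$.
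\end{itemize}
\end{lemma}
\begin{proof}
If the columns of $B_F(x)$ are dependent, both determinants vanish. Otherwise write $B_F(x)=UC$, where $U$ has orthonormal columns and $C$ is invertible. The eigenvalues $\theta_j$ of $U^TMU$ are at least $-\lambda$, and
\[
\Delta^M_F(x)=(\det C)^2\prod_j\theta_j,\qquad \Delta_F^{M'}(x)=(\det C)^2\prod_j(\theta_j+t).
\]
The ratio $|\theta_j|/(\theta_j+t)$ is at most $1$ if $\theta_j\ge0$, and at most $\lambda/(t-\lambda)\le1$ if $\theta_j<0$. This proves i).

If $M_F$ is not positive definite, then neither is $B_F(x)^TMB_F(x)$, so some $\theta_j\le0$. Hence either $\Delta_F^M(x)\le0$, or at least two of the $\theta_j$ are negative. In both cases ii) follows.
\end{proof}

\subsection{A uniform margin}
Copositivity enters the proof only through the following lemma. It gives a lower bound on the sum in Lemma~\ref{lem:sum} that is of first order in the smallest eigenvalue.

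\begin{lemma}\label{lem:first}
Let $M\in\COP_n$ have smallest eigenvalue $-\lambda$, where $0<\lambda\le\frac1{5n}$. Then
\[
e^T\psi(M)e\ge\frac{\lambda}{1+\lambda}.
\]
\end{lemma}
\begin{proof}
Let $y=(I+M)^{-1}e$ and $\tau=\|y-e\|_2$. Since $e-y=My$, we have
\[
e^T\psi(M)e=e^TMy=(y+My)^TMy=y^TMy+\tau^2 .
\]

Assume first that $\tau\le1$, so that $y\ge(1-\tau)e$. Let $v$ be a unit eigenvector for $-\lambda$. Both vectors $y\pm(1-\tau)v$ are nonnegative. Adding the values of the quadratic form of $M$ at these two vectors gives $2y^TMy-2\lambda(1-\tau)^2\ge0$. Therefore
\[
e^T\psi(M)e\ge\lambda(1-\tau)^2+\tau^2\ge\frac{\lambda}{1+\lambda}.
\]

Assume now that $\tau>1$. Then $\|y\|_2\le\sqrt n+\tau\le2\sqrt n\,\tau$, and so
\[
e^T\psi(M)e\ge\tau^2-\lambda\|y\|_2^2\ge(1-4n\lambda)\tau^2\ge\tfrac15\ge\lambda.\qedhere
\]
\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{prop:margin}
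Let $n\ge5$, and let $M\in\COP_n$ be not positive semidefinite. For every $z\in\R^n_{++}$ there is $k\in\{0,\dots,n-1\}$ such that
\begin{equation}\label{eq:margin}
R_k(z)>\frac{1}{64n^4}\,|R_k|(z).
\end{equation}
\end{proposition}
\begin{proof}
We start with two normalizations. Let $D_z=\Diag(z)$. The matrix $D_zMD_z$ is copositive, is not positive semidefinite, and has the same families $\CF_k$ as $M$. Moreover, $\Delta_F^{D_zMD_z}(x)=(z^F)^2\Delta_F^M(D_zx)$, and hence
\[
R_k^{D_zMD_z}(x)=R_k^M(D_zx).
\]
So we may assume that $z=e$. Next, $R_k^{cM}=c^{k+1}R_k^M$ for $c>0$, so multiplying $M$ by a positive scalar does not affect~\eqref{eq:margin}. Thus we may assume that the smallest eigenvalue of $M$ is $-\lambda$, with
\[
\lambda=\frac{1}{10n^2}.
\]

Put $t=1/n$ and $M'=M+tI$, and write
\[
Z=\det(I+M),\quad Z'=\det(I+M'),\quad \mu=e^T\psi(M)e,\quad \mu'=e^T\psi(M')e.
\]
Then $Z>0$, and $\mu\ge1/(10n^2+1)$ by Lemma~\ref{lem:first}. For each eigenvalue $\theta$ of $M$ we have $1/(1+\theta)\le1.01$ and $1+\theta+t\ge1$. Therefore
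\[
\frac{1+\theta+t}{1+\theta}\le1+1.01\,t,\qquad \frac{\theta+t}{1+\theta+t}-\frac{\theta}{1+\theta}=\frac{t}{(1+\theta)(1+\theta+t)}\le1.01\,t .
\]
Since $nt=1$ and $\|e\|_2^2=n$, it follows that
\begin{equation}\label{eq:shift}
Z'\le\exp(1.01)\,Z\le3Z,\qquad \mu'\le\mu+1.01\le11n^2\mu .
\end{equation}

We first bound $\sum_kR_k(e)$ from below. The sets $F$ outside $\CF_0\cup\dots\cup\CF_{n-1}$ are exactly those for which $M_F$ is not positive definite. Also $\lambda/(t-\lambda)=1/(10n-1)\le1/(9n)$, and all the values $\Delta_F^{M'}(e)$ are nonnegative. Lemma~\ref{lem:compare}~ii), Lemma~\ref{lem:sum} and~\eqref{eq:shift} give
\begin{equation}\label{eq:lowerR}
\begin{aligned}
\sum_{k=0}^{n-1}R_k(e)&\ge\sum_{F\subseteq[n]}\Delta^M_F(e)-\frac1{81n^2}\sum_{F\subseteq[n]}\Delta_F^{M'}(e)
=Z\mu-\frac{Z'\mu'}{81n^2}\\
&\ge\Big(1-\frac{33}{81}\Big)Z\mu\ \ge\ \frac{Z\mu}{2}\ \ge\ \frac{Z}{21n^2}.
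\end{aligned}
\end{equation}

We now bound the coefficients from above. Fix $F$, and let $(\delta_{ij})$ be the symmetric matrix of the quadratic form $\Delta_F^M$. By Lemma~\ref{lem:compare}~i) and the parallelogram law for $\Delta_F^{M'}$,
\[
4|\delta_{ij}|=\big|\Delta_F^M(e_i+e_j)-\Delta_F^M(e_i-e_j)\big|\le2\Delta_F^{M'}(e_i)+2\Delta_F^{M'}(e_j).
\]
Hence $\|\Delta_F^M\|_1=\sum_{i,j}|\delta_{ij}|\le n\sum_i\Delta_F^{M'}(e_i)$. Summing over $F$, and using Lemma~\ref{lem:sum} and $\psi(M')\preceq I$, we get
\begin{equation}\label{eq:upperR}
\sum_{k=0}^{n-1}|R_k|(e)\le\sum_{F\subseteq[n]}\|\Delta_F^M\|_1\le n\,Z'\operatorname{tr}\psi(M')\le3n^2Z.
\end{equation}

Since $\frac1{21}>\frac3{64}$, inequalities~\eqref{eq:lowerR} and~\eqref{eq:upperR} show that
\[
\sum_{k=0}^{n-1}\Big(R_k(e)-\frac1{64n^4}|R_k|(e)\Big)>0 .
\]
At least one summand is therefore positive.
\end{proof}

The index $k$ does depend on the point, as the following example shows.

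\begin{example}
Let $H=M_{C_5}$ be the Horn matrix. Its principal minors of order two vanish, so only $R_0$ and $R_1$ are nonzero. With indices modulo $5$,
\[
R_0=x^THx,\qquad R_1=4\sum_{i=1}^5x_i^2\,(x_{i+1}x_{i+2}+x_{i-1}x_{i-2}-x_{i-1}x_{i+1}).
\]
At the limit points $z=(1,u,1,0,0)$ of $\R^5_{++}$, with $u>0$, we find
\[
\frac{R_0(z)}{|R_0|(z)}=1-\frac{4}{(u+2)^2},\qquad \frac{R_1(z)}{|R_1|(z)}=\frac{2-u}{2+u}.
\]
The first ratio tends to $0$ as $u\to0$, and the second is negative for $u>2$. The larger of the two is always at least $1/3$.
\end{example}

\section{Exactness of the hierarchy $\tQ_n^{(r)}$}\label{sec:global}

In this section we combine the forms $R_k$ into a single form with nonnegative coefficients, and deduce our main theorem.

\subsection{From values to coefficients}
Results that produce nonnegative coefficients from pointwise positivity go back to \citet{Polya}; versions with a free multiplier were studied by \citet{Handelman} and by \citet{EMT}. We need a degree bound that does not depend on the coefficients. The next lemma is an analogue over the reals of the effective tropical results of \citet{GP} and \citet{ABG}. In particular, the idea of dilating a Newton polytope by a factor of about $n$, so that a vertex can be split off, appears in~\cite{ABG}.

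\begin{lemma}\label{lem:dominate}
Let $d\ge1$ and $T=|\N^n_d|$. Let $u,v\in\CN_{n,d}$ with $u\ne0$, and assume that $u(z)\ge T^2v(z)$ for all $z\in\R^n_{++}$. Then there is a nonzero $h\in\CN_{n,(n-1)d}$ such that $hu\ge_c hv$.
\end{lemma}
\begin{proof}
Write $u=\sum_{\sigma\in S}u_\sigma x^\sigma$ with all $u_\sigma>0$, and $v=\sum_\tau v_\tau x^\tau$. For $\gamma\in\N^n$, let
\[
P_\gamma=\Big\{t\in\R^S_+:\sum_{\sigma\in S}t_\sigma\sigma=\gamma\Big\},\qquad w(\gamma)=\max_{t\in P_\gamma}\ \prod_{\sigma\in S}u_\sigma^{t_\sigma},
\]
with $w(\gamma)=0$ if $P_\gamma$ is empty. Every $t\in P_\gamma$ satisfies $\sum_\sigma t_\sigma=|\gamma|/d$, so $P_\gamma$ is a polytope. We claim the following.
\begin{itemize}
\item[(a)] $w(\gamma)w(\gamma')\le w(\gamma+\gamma')$ for all $\gamma,\gamma'\in\N^n$.
\item[(b)] If $|\gamma|=nd$ and $w(\gamma)>0$, then $w(\gamma)\le u_\sigma w(\gamma-\sigma)$ for some $\sigma\in S$ with $\sigma\le\gamma$.
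\item[(c)] $v_\tau\le w(\tau)/T$ for all $\tau\in\N^n_d$.
\end{itemize}

Property (a) holds because $P_\gamma+P_{\gamma'}\subseteq P_{\gamma+\gamma'}$.

For (b), the logarithm of the objective is linear in $t$, so the maximum is attained at a vertex $t$ of $P_\gamma$. A vertex has at most $n$ nonzero coordinates. These add up to $n$, so $t_\sigma\ge1$ for some $\sigma$. Lowering $t_\sigma$ by one shows that $\gamma-\sigma\ge0$, and gives a point of $P_{\gamma-\sigma}$ with objective value $w(\gamma)/u_\sigma$.

For (c), assume $v_\tau>0$ and consider the linear program
\[
\max\{\tau^Ty:\ y\in\R^n,\ \sigma^Ty\le-\log u_\sigma\text{ for all }\sigma\in S\}.
\]
It is feasible, as we can take for $y$ a large negative multiple of $e$. If $y$ is feasible and $z_i=\exp(y_i)$, then $u(z)\le T$, and so $v_\tau z^\tau\le v(z)\le1/T$. Thus the optimal value is at most $-\log(Tv_\tau)$. By linear programming duality, there is $t\in P_\tau$ with $-\sum_\sigma t_\sigma\log u_\sigma\le-\log(Tv_\tau)$. This proves (c).

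Now let
\[
h=\sum_{\beta\in\N^n_{(n-1)d}}w(\beta)\,x^\beta .
\]
This form is nonzero, since $w((n-1)\sigma)>0$ for $\sigma\in S$. Let $\gamma\in\N^n_{nd}$. By (b), the coefficient of $x^\gamma$ in $hu$ is at least $w(\gamma)$. By (c) and (a), its coefficient in $hv$ is
\[
\sum_{\tau\in\N^n_d,\ \tau\le\gamma}v_\tau\,w(\gamma-\tau)\le\frac1T\sum_{\tau\in\N^n_d,\ \tau\le\gamma}w(\tau)\,w(\gamma-\tau)\le w(\gamma).\qedhere
\]
\end{proof}

By taking powers, a small margin can be amplified to the factor $T^2$ that this lemma requires. This works even when the form that has the margin varies from point to point.

\begin{proposition}\label{prop:glue}
Let $f_1,\dots,f_m$ be nonzero forms in $n$ variables, of positive degrees $d_1,\dots,d_m$, and let $D=d_1+\dots+d_m$. Let $\varepsilon>0$, and assume that for every $z\in\R^n_{++}$ there is $k$ with $f_k(z)\ge\varepsilon|f_k|(z)$. Let $s$ be a positive integer such that
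\begin{equation}\label{eq:s}
(1+\varepsilon)^s\ge m\,(sD+1)^{2n-2}.
\end{equation}
Then there are nonzero forms $\phi_k\in\CN_{n,\,nsD-d_k}$ such that $\sum_{k=1}^m\phi_kf_k\ge_c0$.
\end{proposition}
\begin{proof}
Let $b_k=|f_k|$ and $a_k=|f_k|+f_k$. Both belong to $\CN_{n,d_k}$, and $b_k\ne0$. Define $u,v\in\CN_{n,sD}$ by
\[
u=\sum_{k=1}^ma_k^s\prod_{j\ne k}b_j^s,\qquad v=m\prod_{j=1}^mb_j^s .
\]
For each $z\in\R^n_{++}$, some $k$ satisfies $a_k(z)\ge(1+\varepsilon)b_k(z)$. By~\eqref{eq:s},
\[
u(z)\ge\frac{(1+\varepsilon)^s}{m}\,v(z)\ge|\N^n_{sD}|^2\,v(z)>0 .
\]
Lemma~\ref{lem:dominate} gives a nonzero $h\in\CN_{n,(n-1)sD}$ with $h(u-v)\ge_c0$. Since $a_k-b_k=f_k$, we have
\[
u-v=\sum_{k=1}^m(a_k^s-b_k^s)\prod_{j\ne k}b_j^s=\sum_{k=1}^m\chi_kf_k,\qquad\text{where }\ \chi_k=\Big(\sum_{i=0}^{s-1}a_k^ib_k^{s-1-i}\Big)\prod_{j\ne k}b_j^s .
\]
Each $\chi_k$ is a nonzero element of $\CN_{n,sD-d_k}$, so we can take $\phi_k=h\chi_k$.
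\end{proof}

\subsection{The main theorem}
For $n\le4$ we have $\tQ_n^{(0)}=\COP_n$ by Diananda's theorem~\cite{Diananda}. We now treat all other dimensions.

\begin{theorem}\label{thm:main}
Let $n\ge5$. Then $\tQ_n^{(r)}=\COP_n$ for every $r\ge2000\,n^8\lceil\log_2n\rceil$.
\end{theorem}
\begin{proof}
Let $M\in\COP_n$. If $M\succeq0$, then $M\in\tQ_n^{(0)}$. So assume that $M$ is not positive semidefinite, and let $K=\{k:R_k\ne0\}$. Inequality~\eqref{eq:margin} is strict, so the index $k$ given by Proposition~\ref{prop:margin} always lies in $K$. Hence the forms $R_k$ with $k\in K$ satisfy the hypothesis of Proposition~\ref{prop:glue}, with
\[
\varepsilon=\frac1{64n^4},\qquad m=|K|\le n,\qquad D=\sum_{k\in K}(2k+2)\le n(n+1)\le\tfrac65n^2 .
\]

Let $\ell=\lceil\log_2n\rceil\ge3$ and $s=24n\ell/\varepsilon=1536\,n^5\ell$. Since $n\le2^\ell$ and $2000\,\ell\le2^{5\ell}$, we have
\[
sD+1\le2000\,n^7\ell\le2^{12\ell}.
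\]
As $(1+\varepsilon)^{1/\varepsilon}\ge2$, it follows that
\[
m\,(sD+1)^{2n-2}\le2^{\ell}\cdot2^{24\ell(n-1)}\le2^{24n\ell}\le(1+\varepsilon)^s,
\]
which is~\eqref{eq:s}.

Put $r_0=nsD-2$. Proposition~\ref{prop:glue} gives nonzero forms $\phi_k\in\CN_{n,r_0-2k}$ such that $\sum_{k\in K}\phi_kR_k\in\CN_{n,r_0+2}$. The form
\[
p=\sum_{k\in K}\phi_kE_k
\]
is a nonzero element of $\CN_{n,r_0}$. By Lemma~\ref{lem:squares},
\[
p\cdot x^TMx=\sum_{k\in K}\phi_k\,\big(E_k\cdot x^TMx-R_k\big)+\sum_{k\in K}\phi_kR_k\ \in\ \CH_{n,r_0}.
\]
Thus $M\in\tQ_n^{(r_0)}$. Since $r_0\le2000\,n^8\ell$ and the cones increase with $r$, the theorem follows.
\end{proof}

We denote by $r(n)$ the least $r$ with $\tQ_n^{(r)}=\COP_n$. Replacing $\COP_n$ by $\tQ_n^{(r(n))}$ in any copositive program leaves its feasible set unchanged. For instance, for every $Q\in\CS^n$,
\[
\min\{x^TQx: x\in\R^n_+,\ e^Tx=1\}=\max\{t:Q-tJ\in\tQ_n^{(r(n))}\}.
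\]

Theorem~\ref{thm:main} also has a consequence for Hilbert's 17th problem. For arbitrary nonnegative polynomials, the degree bound of \citet{LPR} is a tower of five exponentials. Call a form \emph{even} if it is a polynomial in $x_1^2,\dots,x_n^2$.

\begin{corollary}\label{cor:hilbert}
Let $f$ be a nonnegative even quartic form in $n\ge5$ variables. There is a nonzero sum of squares of monomials $h$, with positive weights and of degree at most $4000\,n^8\lceil\log_2n\rceil$, such that $hf$ is a sum of squares.
\end{corollary}
\begin{proof}
We have $f=\sum_{i,j}M_{ij}x_i^2x_j^2$ for a copositive matrix $M$. Substitute $x_i^2$ for $x_i$ in the certificate given by Theorem~\ref{thm:main}, and take $h=p(x_1^2,\dots,x_n^2)$.
\end{proof}

\section{Graphs with high $\tnu$-rank}\label{sec:lower}

In this section we prove lower bounds on $\tth^{(r)}(G)$. By~\eqref{eq:chain}, they apply to all four hierarchies.

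\subsection{Ruling out every multiplier}
Lower bounds for sos hierarchies are usually proved with a pseudo-expectation, that is, a linear functional imitating a distribution on large stable sets. Such a functional vanishes on each monomial whose support contains an edge. So it gives no direct information on a multiplier made up of such monomials. We get around this by translating the variables.

\begin{lemma}\label{lem:transfer}
Let $G=([n],E)$ be a graph, let $r\in\N$ and let $\kappa>0$. Let $L$ be a linear functional on the polynomials of degree at most $r+2$, with $L(1)=1$. Assume the following.
\begin{itemize}
\item[(i)] $L$ vanishes on all multiples of degree at most $r+2$ of the polynomials $x_i^2-x_i$ for $i\in[n]$, $x_ix_j$ for $\{i,j\}\in E$, and $e^Tx-\kappa$.
\item[(ii)] $L(x^\beta g^2)\ge0$ for all $\beta\in\N^n$ and all polynomials $g$ with $|\beta|+2\deg g\le r+2$.
\end{itemize}
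Then $\tth^{(r)}(G)\ge\kappa$. If \textup{(ii)} is assumed only for $\deg g\le1$, then $\tnu^{(r)}(G)\ge\kappa$.
\end{lemma}
\begin{proof}
Let $t<\kappa$, $M=t(A_G+I)-J$ and $q(x)=x^TMx$. By (i), for $|\gamma|\le r$ we have
\[
L(x^\gamma q)=(t\kappa-\kappa^2)\,L(x^\gamma).
\]
Let $c=\max_i|(Me)_i|$. The numbers $L(x^\gamma x_i)$ are nonnegative by (ii), and their sum over $i$ is $\kappa L(x^\gamma)$. Since $q(x+\eta e)=q(x)+2\eta(Me)^Tx+\eta^2e^TMe$, for $\eta>0$ we obtain
\[
L\big(x^\gamma q(x+\eta e)\big)\le\big(t\kappa-\kappa^2+2\eta c\kappa+\eta^2nc\big)L(x^\gamma)\qquad\text{for all }|\gamma|\le r .
\]
Fix $\eta>0$ so small that the factor in parentheses is negative, and call this factor $-\delta$.

Let $p\in\CN_{n,r}$ be nonzero. The polynomial $p(x+\eta e)$ has nonnegative coefficients, and its constant term $p(\eta e)$ is positive. Therefore
\begin{equation}\label{eq:neg}
L\big(p(x+\eta e)\,q(x+\eta e)\big)\le-\delta\,p(\eta e)<0 .
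\end{equation}
On the other hand, the substitution $x\mapsto x+\eta e$ turns a term $x^\beta g^2$ into a nonnegative combination of terms $x^{\beta'}g(x+\eta e)^2$ with $\beta'\le\beta$. So if $pq\in\CH^+_{n,r}$, then (ii) contradicts~\eqref{eq:neg}. If $pq\in\CH_{n,r}$, then the case $\deg g\le1$ of (ii) already gives the contradiction.
\end{proof}

\subsection{Line graphs of odd complete graphs}
Let $\Lambda_a$ be the line graph of $K_{2a+1}$. Its stable sets are the matchings of $K_{2a+1}$, so $\alpha(\Lambda_a)=a$. These graphs are classical hard instances for lift-and-project methods~\cite{ST} and for sos proofs~\cite{Grigoriev}.

For odd $N$, take a variable $x_f$ for each edge $f$ of $K_N$. For $0\le s\le(N-1)/2$, let
\[
y_s(N)=\prod_{j=0}^{s-1}\frac1{N-1-2j}>0 .
\]
Define a functional $L_N$ on the polynomials of degree at most $(N-1)/2$ as follows. If the support of $\gamma$ is a matching with $s$ edges, then $L_N(x^\gamma)=y_s(N)$. Otherwise $L_N(x^\gamma)=0$.

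For every node $v$ of $K_N$ and every $\gamma$ with $|\gamma|<(N-1)/2$, we have
\[
L_N\Big(x^\gamma\sum_{f\ni v}x_f\Big)=L_N(x^\gamma).
\]
Indeed, both sides vanish unless the support of $\gamma$ is a matching $S$, say of size $s$. If $S$ covers $v$, only the edge of $S$ through $v$ contributes. Otherwise $N-1-2s$ edges contribute $y_{s+1}(N)$ each. Summing over $v$ gives
\begin{equation}\label{eq:size}
L_N\big(x^\gamma(e^Tx-N/2)\big)=0\qquad\text{for all }|\gamma|<(N-1)/2 .
\end{equation}

The following result is the form in which Potechin proves his lower bound for the MOD~2 principle.

\begin{theorem}[{\citet[Theorem 1.2 and Section 3]{Potechin}}]\label{thm:potechin}
Let $N$ be odd. Then $L_N(g^2)\ge0$ for every polynomial $g$ with $4\deg g<N$.
\end{theorem}

For the hierarchy $\tnu^{(r)}$ we need only the case $\deg g\le1$, which is easy to check directly. Constant $g$ are trivial, so let $N\ge5$. By~\eqref{eq:size}, we may replace the constant term $g_0$ of $g$ by $2g_0e^Tx/N$, and so assume that $g=c^Tx$. Then
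\[
L_N(g^2)=y_2(N)\;c^T\big((N-3)I+W\big)c,
\]
where $W$ is the adjacency matrix of the Kneser graph on the edges of $K_N$. The eigenvalues of $W$ are $\binom{N-2}2$, $1$ and $-(N-3)$, so $L_N(g^2)\ge0$.

\begin{theorem}\label{thm:matching}
For every $a\ge2$, we have $\tth^{(a-2)}(\Lambda_a)\ge a+\frac12$. Consequently, the $\tnu$-rank, the $\tth$-rank, the $\vartheta$-rank and the $\nu$-rank of $\Lambda_a$ are all equal to $\alpha(\Lambda_a)-1$.
\end{theorem}
\begin{proof}
Let $N=2a+1$. We apply Lemma~\ref{lem:transfer} with $L=L_N$, $r=a-2$ and $\kappa=N/2$. Condition (i) follows from the definition of $L_N$ and from~\eqref{eq:size}.

To check (ii), let $|\beta|+2\deg g\le a$. If the support $S$ of $\beta$ is not a matching, then $L_N(x^\beta g^2)=0$. Otherwise, let $s=|S|$ and $N'=N-2s$. Let $\bar g$ be obtained from $g$ by setting $x_f=1$ for $f\in S$, and $x_f=0$ for all other edges that meet an edge of $S$. This is a polynomial in the edges of the complete graph on the $N'$ uncovered nodes. Since $y_{s+j}(N)=y_s(N)\,y_j(N')$, we have
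\[
L_N(x^\beta g^2)=y_s(N)\,L_{N'}(\bar g^2).
\]
Moreover, $4\deg\bar g\le2(a-s)<N'$. So this value is nonnegative by Theorem~\ref{thm:potechin}, and the first claim follows.

By~\eqref{eq:chain}, all four ranks are then at least $a-1$. They are at most $a-1$ by Theorem~\ref{thm:BV}.
\end{proof}

\subsection{A bound linear in the number of vertices}
The graph $\Lambda_a$ has $a(2a+1)$ vertices, so Theorem~\ref{thm:matching} only gives $r(n)=\Omega(\sqrt n)$. For a linear bound we use systems of parity equations.

\begin{theorem}[\citet{Grigoriev}, \citet{Schoenebeck}]\label{thm:xor}
There are an integer $C\ge1$ and a real $c_0>0$ with the following property. For all large $N$, there is a system of $m=CN$ equations $z_iz_jz_k=b$, each with $b\in\{\pm1\}$ and three distinct indices in $[N]$, such that:
\begin{itemize}
\item[i)] no $z\in\{\pm1\}^N$ satisfies more than $2m/3$ of the equations;
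\item[ii)] there is a linear functional $\mathcal E$ on the polynomials of degree at most $c_0N$, with $\mathcal E(1)=1$, that is nonnegative on squares and vanishes on the multiples of each $z_i^2-1$ and of each polynomial $z_iz_jz_k-b$ of the system.
\end{itemize}
\end{theorem}

We pass from equations to graphs by the reduction of \citet{FGLSS}, as is done for the Lasserre hierarchy in~\cite{Schoenebeck,Tulsiani}.

\begin{theorem}\label{thm:linear}
There is $c>0$ such that, for all large $n$, some graph $G$ on $n$ vertices satisfies $\tth^{(r)}(G)\ge\frac32\alpha(G)$ for all $r\le cn$. In particular, for all large $n$,
\[
cn<r(n)\le2000\,n^8\lceil\log_2n\rceil .
\]
\end{theorem}
\begin{proof}
Let $N=\lfloor n/(4C)\rfloor$ and take the system from Theorem~\ref{thm:xor}. For each equation, create four vertices, one for each assignment of its three variables that satisfies it. Join two vertices if they give different values to a common variable. Finally, add $n-4m$ vertices that are adjacent to all other vertices. A stable set of size at least two consists of compatible satisfying assignments of distinct equations. Hence $\alpha(G)\le2m/3$.

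If a vertex $v$ gives the values $a_i,a_j,a_k$ to $z_i,z_j,z_k$, let
\[
u_v=\tfrac18(1+a_iz_i)(1+a_jz_j)(1+a_kz_k).
\]
For the added vertices, let $u_v=0$. Let $r$ satisfy $6(r+2)\le c_0N$, and define $L(f)=\mathcal E(f(u))$ for $\deg f\le r+2$.

Modulo the polynomials $z_i^2-1$, we have $u_v^2\equiv u_v$, and $u_vu_w\equiv0$ when $v$ and $w$ are adjacent. These reductions do not increase degrees. The four polynomials $u_v$ belonging to an equation $z_iz_jz_k=b$ add up to $1+\frac b2(z_iz_jz_k-b)$. So condition (i) of Lemma~\ref{lem:transfer} holds with $\kappa=m$. Condition (ii) holds because
\[
L(x^\beta g^2)=\mathcal E\big((u^\beta g(u))^2\big)\ge0,
\]
where the square has degree at most $6(r+2)$. Thus $\tth^{(r)}(G)\ge m\ge\frac32\alpha(G)$. For large $n$ this covers all $r\le cn$, with $c=c_0/(25C)$.

For these $r$, the copositive matrix $M_G$ is not in $\tQ_n^{(r)}$, so $r(n)>cn$. The upper bound is Theorem~\ref{thm:main}.
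\end{proof}

\section{Conclusion and Discussion}

With a free multiplier, monomials and squares of linear forms suffice to certify every copositive matrix, and the degree needed is polynomial in $n$. For graph matrices, the worst case over all graphs with a given stability number $a$ is exactly $a-1$, whether or not the multiplier is free.

The true growth of $r(n)$ remains open. We have not optimized the exponent in Theorem~\ref{thm:main}. A factor $n^4$ comes from the margin in Proposition~\ref{prop:margin}, a factor $n^2$ from the total degree of the forms $R_k$, and a factor $n^2\log n$ from Proposition~\ref{prop:glue}. We know of no obstruction to $r(n)=O(n)$. The first unknown value is $r(6)$.

Theorem~\ref{thm:main} expresses copositivity of a given matrix as a semidefinite feasibility problem of size $2^{O(n\log n)}$, so it does not conflict with the hardness of the problem. Nor does it conflict with~\cite{BKT}, since the certificate is bilinear in the matrix and the multiplier. In our construction, the multiplier depends on the minors of $M$ in a complicated way. It would be useful to find a simpler choice, comparable to the linear multiplier that suffices for $n=5$.

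\end{document}
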